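# Columnar ordering and large fugacity expansion for sliding hard rectangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study parallel $w\times h$ hard rectangles on the square lattice, with $2\le w\le h$ and $h\ge3$. These particles slide: they have infinitely many perfect coverings. We prove that at high fugacity they order in columns, with exactly $w$ extremal periodic Gibbs states if $w<h$, and $2w$ if $w=h$. The pressure is analytic and is given by a convergent cluster expansion around independent columns. This establishes the leading terms of its expansion in fractional powers of the inverse fugacity.

## 1. Introduction

In hard-core lattice particle systems, order is produced by entropy alone. For nearest-neighbor exclusion on $\mathbb Z^2$, Gaunt and Fisher [GF65] expanded the pressure in powers of the inverse fugacity, and Dobrushin [Do68] proved that one sublattice is selected at high fugacity. Jauslin and Lebowitz [JL17, JL18] proved crystalline order, and the convergence of the Gaunt-Fisher expansion, for a class of *non-sliding* particles. Crystallization has since been proved for particles that do not tile [MSS19, HJ24] and for mixtures [He26a]. All of these results require a finite number of close packings.

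That requirement fails for a rectangle, since whole columns of a perfect covering can be moved at no cost. For such *sliding* particles, formal expansions [BN67, RD12, NKR15] predict a *columnar* phase, in which translation invariance is broken in one direction only. To our knowledge, the only rectangle for which this has been proved is the $2\times2$ square, by Hadas and Peled [HP22]. Their proof uses reflection positivity, which is not available for larger rectangles. He [He26b] recently posed the case of parallel rectangles of large aspect ratio as an open problem.

Here we prove columnar order for all the remaining rectangles whose sides are at least 2. This solves He's problem, with no condition on the aspect ratio, and covers $k\times k$ squares for every $k\ge3$.

### 1.1. Description of the model

We draw the sites of $\mathbb Z^2$ as unit squares and measure distances in the sup norm. The particle with *root* $(x,y)$ covers $\{x,\dots,x+w-1\}\times\{y,\dots,y+h-1\}$. We call $x$ its abscissa and $y$ its ordinate. A configuration $X$ is a set of non-overlapping particles, and an uncovered site is a *vacancy*. The partition function and the pressure are

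$$\Xi_\Lambda(z)=\sum_{X\text{ rooted in }\Lambda}z^{|X|},\qquad p(z)=\lim_{\Lambda\uparrow\mathbb Z^2}\frac1{|\Lambda|}\log\Xi_\Lambda(z),$$

with the limit taken along squares. A Gibbs state is *periodic* if it is invariant under a finite-index group of translations. For small $z$, the Mayer expansion converges and the Gibbs state is unique [Ru69].

### 1.2. High-fugacity expansion

The *phases* are the symbols $(V,a)$ with $0\le a<w$ and, when $w=h$, also the symbols $(H,a)$. A particle is $(V,a)$-*aligned* if its abscissa is $a$ modulo $w$, and $(H,a)$-aligned if its ordinate is. A configuration is $\sigma$-aligned on a set if every particle meeting that set is $\sigma$-aligned.

Define $\varepsilon\in(0,1)$, $t$ and $\delta$ by

$$z=(1-\varepsilon)\varepsilon^{-h},\qquad t=1-\varepsilon,\qquad\delta=\varepsilon^{1/w}.$$

Since $z=t\delta^{-wh}$, we may give weight $t$ to each particle and $\delta$ to each vacancy, after factoring out $\delta^{-1}$ per site.

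A $(V,a)$-aligned configuration consists of independent columns. Each is a stack of particles, of weight $t$, and of empty $w\times1$ rectangles, of weight $\varepsilon$. Because $t+\varepsilon=1$, the pressure of aligned configurations is $p_0=-\log\delta$. Lagrange inversion of $\varepsilon=z^{-1/h}(1-\varepsilon)^{1/h}$ gives, for large $z$,

$$p_0(z)=\frac1{wh}\left(\log z+\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\binom{j/h-1}{j-1}z^{-j/h}\right).\tag{1}$$

This is the starting point of the formal expansion in [NKR15].

**Theorem.** *Let $2\le w\le h$ and $h\ge3$. There are $z_0,C,c>0$, depending only on $w$ and $h$, such that the following hold for $z>z_0$.*

*(a) Each phase $\sigma$ has an extremal Gibbs state $\mu_\sigma$, and these states are distinct. The state $\mu_{(V,a)}$ is invariant under $w\mathbb Z\times\mathbb Z$, and is the translate of $\mu_{(V,0)}$ by $(a,0)$. In this state, as $z\to\infty$, the probability that $(x,y)$ is a root tends to $1/h$ if $x\equiv a \pmod w$, and to $0$ otherwise. When $w=h$, $\mu_{(H,a)}$ is the reflection of $\mu_{(V,a)}$ in the diagonal.*

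*(b) Every periodic Gibbs state is a convex combination of the $\mu_\sigma$.*

*(c) Let $|F|,|G|\le1$. If $F$ depends on the roots in a square of side $b$, and $G$ on the roots at distance at least $d$ from that square, then*

$$|\mu_\sigma(FG)-\mu_\sigma(F)\mu_\sigma(G)|\le Cb^2\exp\left(-\frac{c\,d}{z^{1/h}\log^2z}\right).$$

*(d) The pressure is real analytic on $(z_0,\infty)$, is given by the convergent cluster expansion (11) below, and satisfies*

$$0\le p(z)-p_0(z)\le z^{-1}(\log z)^C.$$

In particular, these systems have a phase transition. By (d), the terms of (1) with $j<h$ are the true terms of the pressure. An expansion in integer powers of $z^{-1}$ is therefore impossible.

## 2. Proof of the theorem

We construct a contour model whose ground states are the column systems above, and apply Pirogov-Sinai theory [PS75, Za84]. The difficulty is the Peierls condition, because a region can fail to be columnar without containing any vacancy. Such a region loses only entropy. To measure the loss, we reveal a configuration one piece at a time and bound the total weight of the possible next pieces, as in Kraft's inequality. In a columnar region this total is $t+\varepsilon=1$. Elsewhere we show that, on average, it is smaller by a multiple of $\varepsilon$.

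Several ingredients come from earlier work. The faults of §2.1 are the "sticks" of [HP22], where Lemma 1(a,b) appears for $2\times2$ squares. Mesoscopic contours were used for nematic order in [DG13, JLi18]. The spins of §2.2 are a version of Doeblin's splitting of a Markov chain, and §2.6 uses disagreement percolation [Be93]. The main new step is Proposition 5.

We choose constants in this order: a large integer $M$, a small $\kappa>0$, a large $\lambda$, and finally a small $\varepsilon_0$. Let $L=\log(1/\varepsilon_0)$, and define

- $D=\lceil L^3\rceil$ and $R=4whMD$;
- $r=nD$, the smallest multiple of $D$ above $1/(\varepsilon_0L)$;
- $\ell$, the smallest multiple of $2whr$ above $L^2/\varepsilon_0$.

The lattice is partitioned into $\ell\times\ell$ *blocks*, these into $r\times r$ *boxes*, and these into $D\times D$ *plaquettes*. A column of $n$ plaquettes in a box is a *tall strip*, and a row of them is a *wide strip*.

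We take $\varepsilon=\varepsilon_0$, except in statements about the complex disk $\mathbb D=\{|\varepsilon-\varepsilon_0|\le\varepsilon_0\ell^{-2}\}$. The constants $C,c$ never depend on $\varepsilon_0$.

### 2.1. Faults

For a covered site, let $\xi_1$ be the abscissa modulo $w$, and $\xi_2$ the ordinate modulo $h$, of the particle that covers it. Horizontally adjacent covered sites have the same $\xi_1$. Vertically adjacent covered sites have the same $\xi_2$.

A horizontal unit edge is a *fault edge* if it separates two covered sites with different $\xi_1$. A vertical unit edge is a fault edge if it separates two covered sites with different $\xi_2$. A *fault* is a maximal straight run of fault edges, and it is *long* if it has at least $MD$ edges. No particle crosses a fault. We assign each horizontal edge to the site above it, and each vertical edge to the site on its right.

A *flat bar* is an empty $w\times1$ rectangle. When $w=h$, an *upright bar* is an empty $1\times h$ rectangle. When $w<h$, all bars are flat.

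We order sites by increasing $x+y$, breaking ties by $x$. The *root* of a finite set is its first site. This agrees with the definition for particles.

**Lemma 1.** *(a) The edge that would prolong a fault borders a vacancy.*

*(b) A horizontal fault and a vertical fault never cross.*

*(c) Let a flat bar have root $(x,y)$ and no other vacancy within distance 1. Then a vertical fault starts on the left side of $(x,y+1)$ or of $(x,y-1)$, and runs away from the bar. The reflected statement holds for upright bars.*

We choose one fault as in (c) and call it the *ray* of the bar.

*Proof.* (a) If both sites along the next edge are covered, they inherit the values of $\xi_1$, or of $\xi_2$, from the previous two sites.

(b) If both vertical edges at a vertex are fault edges, the particles to its upper right and lower right have the same abscissa. The edge to its right is then not a fault edge.

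(c) The sites $(x,y-1)$ and $(x,y+1)$ have $\xi_2=y$ and $\xi_2=y+1$. The three sites $(x-1,y-1)$, $(x-1,y)$, $(x-1,y+1)$ share one value of $\xi_2$. ∎

**Lemma 2.** *Suppose that within distance $R$ of a site $v$ there are fewer than $wh$ vacancies, and no edge of a long horizontal fault. Then all particles that come within distance $2MD$ of $v$ have the same abscissa modulo $w$. In particular, if $v$ is vacant, the maximal horizontal run of vacancies through $v$ has length divisible by $w$.*

*Proof.* One of the $wh$ annuli $4jMD<\operatorname{dist}(\cdot,v)\le4(j+1)MD$, $0\le j<wh$, contains no vacancy. Consider the loop of sites at distance $(4j+2)MD$ from $v$. By Lemma 1(a), a horizontal fault edge between two of its sites would belong to a long fault. So $\xi_1$ is constant on the loop.

It follows that the number of vacancies in each row inside the loop is divisible by $w$. Suppose a particle with another value of $\xi_1$ meets the inside. It avoids the loop, and each of its $h$ rows contains a vacancy between the particle and the loop. This gives at least $wh$ vacancies, a contradiction. ∎

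Let $C_0=10^wh$. Given $X$, a site $v$ is *tense* if every configuration that contains the particles of $X$ rooted before $v$ has a vacancy within distance $C_0$ of $v$.

**Lemma 3.** *Let $v$ be a vacancy. Suppose that there are at most $w$ vacancies within distance $C_0$ of $v$, and that they contain no $w\times1$ or $1\times h$ rectangle. Then $v$ is tense.*

*Proof.* Take $v=(0,0)$. For some $b=10^jh$ with $0\le j<w$, there is no vacancy at a distance in $(b,10b]$ from $v$. Let $(x_0,y_0)$ be a leftmost vacancy within distance $b$.

The vertical run of vacancies through $(x_0,y_0)$ is shorter than $h$. If the particles at its two ends both had abscissa $x_0$, no particle would fit between them, and there would be an empty $w\times1$ rectangle. So one of them has $\xi_1\not\equiv x_0$ and extends into column $x_0-1$. On the other hand, $\xi_1(x_0-1,y_0)\equiv x_0$.

The sites with $-10b\le x<x_0$ and $|y|\le b+1$ are all covered. Hence there is a horizontal fault edge among them in column $x_0-1$, and its fault extends to column $-5b$. The two particles that border it there are rooted before $v$.

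Exchanging the coordinates, we find two particles rooted before $v$ that border a vertical fault edge in row $-5b$, at $|x|\le b+1$. In a configuration with these four particles and no vacancy within distance $C_0$ of $v$, both faults would continue and cross. This contradicts Lemma 1(b). ∎

### 2.2. Contours

**Columns.** The *state* of an aligned column on a horizontal lattice line is the number $j\in\{0,\dots,h-1\}$ of rows of the crossing particle that lie below the line. It is $0$ if no particle crosses. With weight $t$ per root and $\delta$ per vacancy, the states form a Markov chain with

$$\mathsf P(0,0)=\varepsilon,\qquad\mathsf P(0,1)=t,\qquad\mathsf P(j,j+1\bmod h)=1\quad(j\ne0).$$

Its stationary law $\pi$ is proportional to $(1,t,\dots,t)$. Its eigenvalues solve $\theta^h=\varepsilon\theta^{h-1}+t$, so they equal $\omega\,(1+\varepsilon(\omega^{-1}-1)/h+O(\varepsilon^2))$ with $\omega^h=1$. They are simple at $\varepsilon=0$, so the spectral projections stay bounded. Therefore, on $\mathbb D$,

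$$|\mathsf P^m(j,j')-\pi(j')|\le Ce^{-c\varepsilon_0m}.\tag{2}$$

**Good blocks.** Let $\sigma=(V,a)$, let $Q$ be a block, and put $Q^\sigma=Q+(a,0)$. We call $Q$ *$\sigma$-good* if $X$ is $\sigma$-aligned on $Q^\sigma$, and the square of side $\ell/2$ concentric with $Q^\sigma$ contains a vertical fault edge. All definitions for $(H,a)$ are obtained by reflection in the diagonal. If $Q$ is $\sigma$-good, the two particles at that edge prevent $X$ from being $\sigma'$-aligned on $Q^{\sigma'}$ for any $\sigma'\ne\sigma$.

Let $\mathbf j$ and $\mathbf j'$ be the states of the columns at the bottom and top of $Q^\sigma$. Let $T(\mathbf j,\mathbf j')$ be the total weight of the good fillings of $Q^\sigma$ with these states. On $\mathbb D$,

$$T(\mathbf j,\mathbf j')=\big(1+O(e^{-cL^2})\big)\prod_i\pi(j_i').\tag{3}$$

Without the requirement of a fault edge, this follows from (2). To account for that requirement, consider two adjacent central columns. In any $5h$ consecutive rows, whatever the past, there is probability at least $c\varepsilon_0$ that the left column has no bar while the right one has a bar directly between two particles. This event produces a vertical fault edge. So the fillings without one have relative weight $O(e^{-c\varepsilon_0\ell})$ at $\varepsilon_0$. Passing to $\mathbb D$ changes the modulus of the weight of each site by a factor at most $1+\ell^{-2}$, and (3) follows.

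**Spins.** Put $\zeta=1-\varepsilon_0$ and

$$\chi_\sigma(Q,X)=\mathbf 1_{\{Q\text{ is }\sigma\text{-good}\}}\frac{\zeta\prod_i\pi(j_i')}{T(\mathbf j,\mathbf j')},\qquad\chi_0=1-\sum_\sigma\chi_\sigma.$$

By (3), $|\chi_0|\le2\varepsilon_0$ if $Q$ is good for some phase. Otherwise $\chi_0=1$. For real $\varepsilon\in\mathbb D$, all these numbers lie in $[0,1]$.

We give each block a spin $s(Q)$, which is either a phase or $0$, with weight $\chi_{s(Q)}(Q,X)$. The purpose of this definition is the following property:

$(*)$ *The sum over the fillings of $Q^\sigma$ with states $\mathbf j,\mathbf j'$, weighted by $\chi_\sigma$, equals $\zeta\prod_i\pi(j_i')$. It does not depend on $\mathbf j$.*

Two blocks are adjacent if they share at least a corner. Connectedness and distance for blocks refer to this adjacency. A block is *$\sigma$-correct* if it and its eight neighbors have spin $\sigma$, and *incorrect* if this holds for no phase. A *contour* $\gamma$ is a finite connected component of the incorrect blocks, together with their spins. We write $|\gamma|$ for its number of blocks.

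If a set of blocks and its complement are both connected, and one of them is finite, then its inner boundary is connected [Ti13]. So each component of the complement of a contour carries a well-defined phase. Let $s_\gamma$ be the spin configuration whose only contour is $\gamma$.

**Factorization.** Let $U_\gamma$ be the set of sites that remain after removing $Q^\sigma$ for every $\sigma$-correct block $Q$ of $s_\gamma$. It lies within distance $h$ of $\gamma$. Define

$$\Phi(\gamma)=\zeta^{-|\gamma|}\sum_Y t^{\#\text{roots in }U_\gamma}\,\delta^{\#\text{vacancies in }U_\gamma}\prod\pi(j)\prod_{Q\in\gamma}\chi_{s_\gamma(Q)}(Q,Y).$$

Here $Y$ ranges over the configurations of particles that meet $U_\gamma$. The first product runs over the columns that enter $U_\gamma$ from the top of a $V$-correct block, and the rows that enter it from the right side of an $H$-correct block. The state at the point of entry is $j$.

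Let $\Omega$ be a square made of $N_\Omega$ shifted blocks $Q^\sigma$. For $X$ rooted in $\Omega$, put

$$W(X)=t^{|X|}\delta^{\#\text{vacancies in }\Omega}.$$

If $s=\sigma$ on the blocks outside $\Omega$ and on those within ten blocks of its boundary, then

$$\sum_XW(X)\prod_Q\chi_{s(Q)}(Q,X)=\zeta^{N_\Omega}\prod_{\gamma\text{ contour of }s}\Phi(\gamma).\tag{4}$$

To see this, apply $(*)$ to each correct block. Its neighbors have the same spin, so the shifted blocks fit together and no other factor $\chi$ depends on its filling. States between two correct blocks, and on the boundary of $\Omega$, sum out because $\sum_j\pi(j)=1$. No particle meets two of the sets $U_\gamma$, so what remains is a product.

The weights $\Phi$ are invariant under $\ell\mathbb Z^2$. When $w=h$, they are also invariant under reflection in the diagonal.

### 2.3. The Peierls condition

**Proposition 4.** *For every $\tau$, if $\varepsilon_0$ is small enough, then $|\Phi(\gamma)|\le e^{-\tau|\gamma|}$ for all $\gamma$ and all $\varepsilon\in\mathbb D$.*

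Fix $\gamma$. In this subsection and the next, correctness refers to $s_\gamma$. Let $\gamma^+$ be the union of the blocks within distance 2 of $\gamma$.

Let $\mathcal X_\gamma$ be the set of configurations rooted in $\Omega$ that are $\sigma$-aligned on $Q^\sigma$ whenever $s_\gamma(Q)=\sigma\neq0$. We extend them outside $\Omega$ by aligned particles, with no vacancies. For $X\in\mathcal X_\gamma$ we make the following definitions.

**Clusters.** Link two vacancies if their distance is at most $2R$. The connected components are *clusters*. A cluster is *heavy* if it has at least $wh$ sites, and *light* otherwise.

**Marks.** A tall strip is *marked* if it contains an edge of a long horizontal fault, or lies in an $H$-correct block. A wide strip is marked if it contains an edge of a long vertical fault, or lies in a $V$-correct block. Let $\alpha(B)$ and $\beta(B)$ be the fractions of tall and wide strips of the box $B$ that are marked. Thus $(\alpha,\beta)=(0,1)$ in $V$-correct blocks, and $(\alpha,\beta)=(1,0)$ in $H$-correct blocks.

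**Types of boxes.** A box is *vertical* if $\alpha<\frac12<\beta$. It is *horizontal* if $w=h$ and $\beta<\frac12<\alpha$. It is *$V$-calm* if all boxes within distance two boxes are vertical, and *$H$-calm* if they are all horizontal. Otherwise it is *agitated*.

**Exceptional strips.** These are:

- all strips of the boxes within distance two of an agitated box;
- the marked tall strips and unmarked wide strips of vertical boxes;
- the marked wide strips and unmarked tall strips of horizontal boxes.

They all lie within distance $5r$ of $\gamma$. Let $\mathcal N$ be their number. Let $\mathcal H$ be the number of vacancies in the heavy clusters that meet $\gamma^+$.

**Proposition 5.** *For suitable $M$ and $\kappa$, every $\lambda>0$, and all small enough $\varepsilon$,*

$$\sum_{X\in\mathcal X_\gamma}W(X)\,e^{\lambda(\mathcal N+\mathcal H)}\le\exp\left(\varepsilon^hL^{6wh+1}\ell^2|\gamma|\right).$$

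*Proof of Proposition 4, given Proposition 5.* Let $\mathcal G(X)$ be the number of blocks of spin $0$ that are good for some phase. We first claim that

$$|\Phi(\gamma)|\le C_1^{|\gamma|}\sum_{X\in\mathcal X_\gamma}W(X)(2\varepsilon_0)^{\mathcal G(X)},\tag{5}$$

where the right side is evaluated at $\varepsilon_0$, and $C_1$ depends only on $w$ and $h$.

In the definition of $\Phi$, bound $|\chi_\sigma|$ by twice the indicator of alignment, and bound $|\chi_0|$ as above. Replacing $\varepsilon$ by $\varepsilon_0$ in the other factors costs a constant per block. Now sum the right side of (5) over the fillings of the correct blocks. This gives the same expression, except that each of the at most $8\ell|\gamma|$ factors $\pi(j')$ becomes $\mathsf P^m(j,j')$ for some $m\ge\ell$. By (2), this proves (5).

Next we claim that

$$25(\mathcal N+\mathcal H+\mathcal G)\ge|\gamma|.\tag{6}$$

Let $Q\in\gamma$. Suppose that the $5\times5$ blocks around $Q$ contain no exceptional strip and no vacancy of a heavy cluster. Their boxes are then all calm and of one type, say $V$. All their wide strips are marked, and none of their tall strips is. By Lemma 2, $X$ is $\sigma$-aligned within distance $3\ell/2$ of $Q$, for a single $\sigma=(V,a)$.

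Let $Q'$ be equal or adjacent to $Q$. If $Q'$ is correct, its phase must be $\sigma$. If it is incorrect, its marks come from faults, so it is $\sigma$-good and its spin is $\sigma$ or $0$. Since $Q$ is incorrect, these nine spins are not all $\sigma$. So some $Q'$ is good and has spin $0$. This proves (6).

Since $h\ge3$, we have $\varepsilon_0^hL^{6wh+1}\ell^2\le1$ for small $\varepsilon_0$. Also $2\varepsilon_0\le e^{-\lambda}$. Then (5), (6) and Proposition 5 give $|\Phi(\gamma)|\le(eC_1e^{-\lambda/25})^{|\gamma|}$, and $\lambda$ is arbitrary. ∎

### 2.4. Proof of Proposition 5

#### Step 1. Caps

A horizontal fault *crosses* a tall strip if $D$ of its edges lie in that strip. For each exceptional tall strip that is crossed, call the lowest crossing its *cap*. When $w=h$, define the caps of exceptional wide strips by reflection.

The *data* of $X$ are the list of its exceptional strips, with their marks and caps. The data determine all marks. Indeed, a box that has a non-exceptional strip is calm, so it has the same type as its neighbors. Its type can therefore be read by following a path to a box whose strips are all exceptional, or to infinity. The type then determines the marks of the non-exceptional strips.

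We fix the data until the end of Step 4.

Let $A=20w^2h^2M$. Dilate each exceptional strip about its center by the factor $jA$, and let $S_j$ be the union of the resulting rectangles. Then:

- $S_1$ contains the $2R$-neighborhood of every exceptional strip;
- $S_{j+1}$ contains the $2whR$-neighborhood of $S_j$;
- $S_4\subset\gamma^+$ and $|S_4|\le CA^2rD\mathcal N$, with $C$ absolute.

A *lane* is an infinite vertical union of tall strips. A plaquette *admits* flat bars if its wide strip is marked and its box is not $H$-calm. It is *screened* from flat bars if its lane has a cap at most $3r$ above it, and no cap within distance $\kappa r$ of it. When $w=h$, make the reflected definitions for upright bars.

For a plaquette $\mathfrak p$, let $k(\mathfrak p)\in\{0,1,2\}$ be the number of kinds of bars that it admits and is not screened from. If $\mathfrak p\not\subset S_1$, then $k(\mathfrak p)=1$.

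**Lemma 6.** *There is an absolute constant $c_0>0$ such that, for $M$ large and $\kappa$ small,*

$$\sum_{\mathfrak p}(1-k(\mathfrak p))\ge c_0\,n\,\mathcal N.$$

*Proof.* All constants in this proof are absolute. Let $e_1,e_2$ be the horizontal and vertical shifts by one box. Put $\bar\alpha=1-\alpha$ and

$$\mathcal E=\sum_B\Big[1-\beta(B)\min_{i=1,2}\bar\alpha(B+ie_2)-\mathbf 1_{w=h}\,\alpha(B)\min_{i=1,2}\big(1-\beta(B+ie_1)\big)\Big].$$

Only finitely many terms are nonzero. We first show that

$$\mathcal N\le Cn\mathcal E.\tag{7}$$

If $w<h$, each term is at least $\frac12(1-\beta(B)+\alpha(B+e_2))$. Hence $2\mathcal E\ge\sum_B(\alpha(B)+1-\beta(B))$. In this sum, a box that is not vertical contributes at least $\frac12$. A vertical box contributes $1/n$ for each marked tall strip and each unmarked wide strip. This gives (7).

If $w=h$, put $d(u,u')=u+u'-2uu'$. Bound each minimum by the average, and use

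$$1-\beta(B)\bar\alpha(B+ie_2)-\alpha(B)\big(1-\beta(B+ie_1)\big)=\tfrac12d\big(\bar\alpha(B),\beta(B+ie_1)\big)+\tfrac12d\big(\bar\alpha(B+ie_2),\beta(B)\big)+\Delta_i(B),$$

where $2\Delta_i(B)=\bar\alpha(B)-\bar\alpha(B+ie_2)+\beta(B+ie_1)-\beta(B)$. The $\Delta_i$ sum to zero, because $\alpha$ and $\beta$ are constant outside a finite set. Hence

$$4\mathcal E\ge\sum_B\ \sum_{e\in\{e_1,2e_1,-e_2,-2e_2\}}d\big(\bar\alpha(B),\beta(B+e)\big).$$

The pairs in this sum form a connected periodic graph on the variables $\bar\alpha(B)$ and $\beta(B)$. Also, $d(u,u')$ is the probability that independent Bernoulli variables of means $u$ and $u'$ differ, so $d$ obeys the triangle inequality. The sum of $d(\bar\alpha(B),\beta(B'))$ over all pairs of boxes at distance at most 4 is therefore at most $C\mathcal E$.

Since $d(u,u')=\frac12-2(u-\frac12)(u'-\frac12)$, every agitated box has, within distance two, a pair with $d\ge\frac12$. In a vertical box, $2d(\bar\alpha,\beta)\ge\alpha+1-\beta$. In a horizontal box, $2d(\bar\alpha,\beta)\ge\beta+1-\alpha$. This gives (7) again.

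Now count the plaquettes of a box $B$ that admit flat bars and are not screened from them. At most $n^2\beta(B)\min_i\bar\alpha(B+ie_2)$ of them lie below unmarked tall strips in both $B+e_2$ and $B+2e_2$.

Any other one lies below a marked tall strip $J$ in one of these two boxes. The strip $J$ is exceptional, because $B$ is agitated or $V$-calm. It does not lie in an $H$-correct block, since $B$ would then have no marked wide strip. So $J$ contains an edge of a long horizontal fault. There are two cases.

- *$J$ is crossed.* Then it has a cap. The plaquette, being unscreened, is within distance $\kappa r$ of a cap in its lane. There are at most $(2\kappa n+3)\mathcal N$ such plaquettes in all.
- *$J$ is not crossed.* Then the long fault crosses the $M-1$ strips immediately to one side of $J$. These are exceptional, for the same reason as $J$. Each crossed strip is used in this way by at most two strips $J$. So there are at most $2\mathcal N/(M-1)$ such $J$, and each accounts for at most $2n$ plaquettes.

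Upright bars are treated by reflection. We obtain

$$\sum_{\mathfrak p}(1-k(\mathfrak p))\ge n^2\mathcal E-C(\kappa+M^{-1}+n^{-1})\,n\mathcal N,$$

and (7) concludes the proof. ∎

#### Step 2. Cutting a configuration into pieces

A cluster is *dissolved* if it is light and disjoint from $S_1$, or heavy and disjoint from $\gamma^+$. Every other cluster is *kept*.

A dissolved cluster lies in calm boxes of one type. If the type is $V$, the cluster is a disjoint union of flat bars. This follows from Lemma 2 for a light cluster, and from alignment in the correct blocks for a heavy one. If the type is $H$, it is a disjoint union of upright bars. We cut each dissolved cluster into these bars and call them *regular*.

Consider a kept cluster that is a single bar. Its ray is long, by Lemma 1(a). Call the bar *stray* if it is upright and rooted in a $V$-calm box, or flat and rooted in an $H$-calm box. Otherwise call it regular.

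The ray of a stray bar has fewer than $2r$ edges. Otherwise it would cross a whole box within distance two, which contradicts calmness. Its edges therefore lie in exceptional strips, and it ends at a vacancy in $S_1$. The cluster of that vacancy is kept, and we call it the *partner* of the bar. A vacancy ends at most 8 faults, so a cluster with $m$ sites is the partner of at most $8m$ bars.

Among the pairs formed by a stray bar and a partner that is itself a bar, choose a maximal family of disjoint pairs. A *compound* is one of these pairs, or a kept cluster that is not a bar. From now on, the words regular and stray refer only to bars that are not in a compound.

By maximality, the partner of every remaining stray bar is contained in a compound. Hence

$$\#\{\text{stray bars}\}\le8\sum_{\text{compounds }P}|P|.\tag{8}$$

The *pieces* of $X$ are its particles rooted in $\Omega$, its regular bars, its stray bars and its compounds. They are disjoint and cover $\Omega$. Call a site *deep* if all sites within distance $h$ of it lie in the same plaquette. The pieces have the following properties.

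**(P1)** Stray bars, pairs and kept light clusters are rooted in $S_2$.

**(P2)** A regular bar rooted outside $S_2$ is flat if its box is $V$-calm, and upright if its box is $H$-calm.

**(P3)** If a regular bar has a deep root, the plaquette of that root admits it. For a dissolved cluster, this holds because the strips outside $S_1$ are not exceptional. For a kept bar, it holds because the long ray starts in the same plaquette.

**(P4)** A compound with at most $w$ sites has a tense root, by Lemma 3.

#### Step 3. Modified weights

We redistribute the weight so that each cap is felt at the sites below it.

For a column of sites $x$ and an integer height $y$, let $y^+$ be the lowest cap of the lane of $x$ at height at least $y$. Let $y^-$ be the larger of $y^+-4r$ and the height of the highest cap strictly below $y$. Put

$$\varphi(x,y)=-\frac{(y-y^-)_+}{\kappa^2r}\quad\text{if }y\not\equiv y^+\pmod h.$$

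Put $\varphi(x,y)=0$ if $y\equiv y^+$, or if $y^+$ does not exist. Then $-4\kappa^{-2}\le\varphi\le0$, and $\varphi$ is supported in $S_1$. Define $\psi$ by reflection if $w=h$, and let $\psi=0$ otherwise.

Define $g=0$ outside $S_4$. On $S_4$, put

$$g(v)=\begin{cases}\dfrac{\varepsilon}{wh}\big(k(\mathfrak p)-1+5\kappa\big)&\text{if }v\in\mathfrak p\text{ is deep},\\[4pt]3\varepsilon&\text{otherwise.}\end{cases}$$

Note that $g\ge0$ outside $S_1$. At most $C|S_4|/D$ sites of $S_4$ are not deep. Having fixed $M$, choose $\kappa$ so small that $\kappa A^2$ is small compared with $c_0$. Lemma 6 then gives

$$\sum_vg(v)\le-c\,\varepsilon rD\mathcal N\le-cL^2\mathcal N.\tag{9}$$

The *gauge factor* of a piece $P$ is

$$\exp\sum_{(x,y)\in P}\left[\frac{\varphi(x,y+1)-\varphi(x,y)}w+\frac{\psi(x+1,y)-\psi(x,y)}h\right].$$

The sums telescope, so the gauge factors of all the pieces of $X$ multiply to 1.

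Define the *modified weight* $\tilde W(P)$ as the product of the ordinary weight ($t$ or $\delta^{|P|}$), the gauge factor, $\exp(-\sum_{v\in P}g(v))$, and the following factors:

- $\kappa$, if $P$ is a stray bar;
- $(\kappa^{-8}e^\lambda)^{|P|}$, if $P$ is a compound;
- $e^{-\sqrt\delta}$, if $P$ is a particle with a tense root in $S_2$;
- $e^{(2C_0+1)^2\sqrt\delta}$ for each vacancy of $P$ within distance $C_0$ of $S_2$.

Every tense site has a vacancy of $X$ within distance $C_0$. Together with (8) and (9), this gives

$$W(X)e^{\lambda\mathcal H}\le e^{-cL^2\mathcal N}\prod_P\tilde W(P).\tag{10}$$

Call $v=(x,y)$ *damped* if $\varphi(x',y)<0$ for some $x\le x'<x+w$, or if $\psi(x,y')<0$ for some $y\le y'<y+h$. We need two bounds on gauge factors.

**(G1)** The gauge factor of a particle of $X$ is at most 1. If its root is damped, the factor is at most $e^{-1/r}$.

To see this, take one of its columns $x'$. If $y$ is the height of a cap, then $\varphi(x',y)=0\ge\varphi(x',y+h)$. Otherwise, since the particle crosses no cap, $y$ and $y+h$ have the same $y^+$, the same $y^-$, and the same residue modulo $h$. So $\varphi(x',y+h)\le\varphi(x',y)$, and the difference is $-h/(\kappa^2r)$ when $\varphi(x',y)<0$. The same argument applies to $\psi$.

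**(G2)** The gauge factor of a bar with an undamped root is at most 1. If the root is also deep, and its plaquette is screened from that kind of bar, the factor is at most $\kappa$.

The first claim holds because $\varphi,\psi\le0$. For the second, take a flat bar. Screening gives $y-y^-\ge\kappa r$, so $\varphi(x',y)=0$ forces $y\equiv y^+$. Then $\varphi(x',y+1)\le-1/\kappa$ in each column of the bar, and $e^{-1/\kappa}\le\kappa$.

#### Step 4. Summation

Reveal the pieces in the order of their roots. At each stage, the next root $v$ is the first uncovered site of $\Omega$. The pieces already revealed determine whether $v$ is tense.

Let $\eta(v)$ be the total modified weight of all possible heavy clusters that are rooted at $v$ and meet $\gamma^+$. We claim that, whatever has been revealed, the possible next pieces have total modified weight at most $1+\eta(v)$.

Suppose first that $v\notin S_3$. By (P1) and (P2), the next piece is a heavy cluster, a particle, or a regular bar of one prescribed kind. The last two have modified weights at most $t$ and $\varepsilon$, which proves the claim.

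Now let $v\in S_3$. A compound $P$ has modified weight at most $(C\delta)^{|P|}$. At most $(CR^2)^m$ clusters of size $m$ contain a given site, and at most $Cr$ pairs have a given root. So the pairs and the light clusters with more than $w$ sites contribute at most

$$Cr\varepsilon^2+C(\delta R^2)^{w+1}=o(\varepsilon).$$

For the moment, leave out the heavy clusters, the compounds with at most $w$ sites, and the factor $e^{-\sqrt\delta}$. By (G1), (G2) and (P3), the total is bounded as follows.

- If $v$ is damped, it is at most $e^{-1/r+\varepsilon}+C\varepsilon$. This is at most 1, because $1/r\sim\varepsilon L$.
- If $v$ is undamped and not deep, it is at most $te^{-2\varepsilon}+2(1+\kappa)\varepsilon+o(\varepsilon)\le1$.
- If $v$ is undamped and deep, write $k=k(\mathfrak p)$ for its plaquette. The total is at most
$$te^{-\varepsilon(k-1+5\kappa)}+(k+2\kappa)\varepsilon+2\kappa\varepsilon+o(\varepsilon)=1-\kappa\varepsilon+o(\varepsilon)\le1.$$
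The first three terms account for the particle, the regular bars and the stray bars.

The compounds with at most $w$ sites contribute at most $C\delta R^2$. By (P1) and (P4), they can occur only if $v$ is a tense site of $S_2$. In that case the factor $e^{-\sqrt\delta}$ lowers the first term of each bound by at least $\sqrt\delta/4$, which exceeds $C\delta R^2$. The claim is proved.

The roots increase strictly. By backward induction on the next root, the sum of $\prod_P\tilde W(P)$ over all $X$ with the given data is at most $\exp\sum_v\eta(v)$. Moreover,

$$\sum_v\eta(v)\le25\ell^2|\gamma|\sum_{m\ge wh}(C\delta R^2)^m\le C\varepsilon^hL^{6wh}\ell^2|\gamma|.$$

It remains to sum (10), multiplied by $e^{\lambda\mathcal N}$, over the data. There are at most $\ell^2|\gamma|$ strips in $\gamma^+$, and each exceptional strip has at most $2(r+1)$ choices of mark and cap. The sum over the data therefore contributes at most

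$$\left(1+2(r+1)e^{\lambda-cL^2}\right)^{\ell^2|\gamma|}\le\exp(\varepsilon^h\ell^2|\gamma|).$$

This proves Proposition 5. ∎

### 2.5. The pressure

Let $\Lambda$ be a finite set of blocks with connected complement. Write $\partial\Lambda$ for its inner boundary, and $\Lambda^\circ$ for its blocks at distance at least 3 from the complement. Using (4), and summing over the spins in $\Lambda^\circ$, define

$$Z^\sigma(\Lambda)=\sum_{s=\sigma\text{ off }\Lambda^\circ}\ \prod_\gamma\Phi(\gamma)=\zeta^{-N_\Omega}\sum_XW(X)\prod_{Q\notin\Lambda^\circ}\chi_\sigma(Q,X).$$

The last expression involves only the phase $\sigma$. Translating it shows that $Z^{(V,a)}(\Lambda)$ does not depend on $a$. The same holds for $Z^{(H,a)}(\Lambda)$.

We now use the standard recursion on external contours [FV17, Ch. 7]. Provided that no denominator vanishes, it writes $Z^\sigma(\Lambda)$ as the partition function of a gas of contours with exterior phase $\sigma$. These contours lie in $\Lambda\setminus\partial\Lambda$, are pairwise disjoint and non-adjacent, and have weights

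$$\Psi(\gamma)=\Phi(\gamma)\prod_I\frac{Z^{\sigma(I)}(I)}{Z^\sigma(I)}.$$

Here $I$ runs over the bounded components of the complement of $\gamma$, and $\sigma(I)$ is the phase of $I$.

We use the cluster expansion in the following form [KP86; FV17, Chs. 5 and 7]. Suppose that such a gas has translation-invariant weights bounded by $e^{-\tau|\gamma|/2}$, with $\tau$ large. Then its partition function is nonzero, and its logarithm is $f|\Lambda|+\Delta$ with $|\Delta|\le|\partial\Lambda|$. The constant $f$ is given by a cluster series that converges absolutely, uniformly in the weights.

We claim that $|\Psi(\gamma)|\le e^{-\tau|\gamma|/2}$ on $\mathbb D$, by induction on the volume of the interior of $\gamma$. Assume the bound for interior volumes less than $m$, and set the weights of all other contours to zero. This truncation does not change $Z^\sigma(I)$ when $|I|\le m$. These partition functions are therefore nonzero.

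If $w<h$, every ratio in $\Psi$ equals 1. If $w=h$, each ratio equals $1$ or $(Z^{(H,0)}(I)/Z^{(V,0)}(I))^{\pm1}$. The two truncated gases are reflections of each other, so they have the same $f$. Each ratio is thus at most $e^{2|\partial I|}$ in modulus. Since $\sum_I|\partial I|\le8|\gamma|$, Proposition 4 gives $|\Psi(\gamma)|\le e^{(16-\tau)|\gamma|}$. This closes the induction.

The weights $\Psi$ are analytic in $\mathbb D$, and hence so is the cluster series $f(\varepsilon)$. Let $\varepsilon\in\mathbb D$ be real, let $\Lambda$ be a square of $N\times N$ blocks, and take $\Omega$ a bounded number of blocks wider. Then $\zeta^{N^2}Z^\sigma(\Lambda)$ differs from $\delta^{N^2\ell^2}\Xi_\Lambda(z)$ by a factor $e^{O(N)}$. Therefore

$$p=p_0+\ell^{-2}\big(\log\zeta+f(\varepsilon)\big).\tag{11}$$

Since $\varepsilon_0$ is an arbitrary small number, $p$ is analytic for large $z$.

Restricting to aligned configurations gives $p\ge p_0$. For the upper bound, apply Proposition 5 to the contour obtained by giving spin $0$ to an $N\times N$ square of blocks. The configuration inside that square is then unconstrained. Letting $N\to\infty$ gives $p-p_0\le\varepsilon^hL^{6wh+1}$. This proves (d).

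### 2.6. The Gibbs states

Now $\varepsilon=\varepsilon_0$, so the $\chi$ are probabilities. We attach spins to any Gibbs state by drawing them independently, given $X$, with these probabilities. Let $\mu^\sigma_\Lambda$ be the law of $(X,s)$ proportional to $W(X)\prod_Q\chi_{s(Q)}$, subject to $s=\sigma$ off $\Lambda^\circ$.

**Markov property.** Let $U$ be a finite set of blocks with connected complement. In a Gibbs state, or in $\mu^{\sigma'}_\Lambda$ with $\Lambda\supset U$, condition on the blocks of $\partial U$ being $\sigma$-correct. Condition also on the spins outside $U$ and on the particles at distance more than $h$ from $U$. Then the spins in $U$ and the particles meeting $U^\circ$ have the law $\mu^\sigma_U$. This follows by applying $(*)$ to the blocks of $\partial U$, as in (4).

**Contours are rare.** For distinct contours $\gamma_1,\dots,\gamma_m$,

$$\mu^\sigma_\Lambda(\gamma_1,\dots,\gamma_m\text{ all occur})\le\prod_ie^{-\tau|\gamma_i|/3}.\tag{12}$$

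Indeed, the external contours have the same law as those of the gas with weights $\Psi$. Given the external contours, their interiors are independent, with laws $\mu_I^{\sigma(I)}$. By induction on the depth of nesting, the probability that a given family occurs, with no other contour surrounding any of its members, is at most $\prod\Psi(\gamma)$. Summing over the possible contours that surround the $\gamma_i$ costs at most a factor $e^m$, which gives (12).

**Convergence.** Let $F$, with $|F|\le1$, depend on the particles meeting a square of blocks $\Delta$. Let $\Delta_q$ be the $q$-neighborhood of $\Delta$. We claim that, for $\Lambda,\Lambda'\supset\Delta_q$,

$$|\mu^\sigma_\Lambda(F)-\mu^\sigma_{\Lambda'}(F)|\le C|\Delta|e^{-q}.\tag{13}$$

Take independent samples from the two measures. Call a block *spoiled* if it fails to be $\sigma$-correct in at least one sample. A path of $q$ spoiled blocks joining points at distance $q-1$ is covered by a chain of contours with their interiors, of total size at least $q$. At most $C^m$ chains of total size $m$ start at a given block. By (12), such a path starts there with probability at most $e^{-q}$.

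Let $\mathcal C$ be the connected component of $\Delta_q^c\cup\{\text{spoiled blocks}\}$ that contains $\Delta_q^c$. Except with probability $C|\Delta|e^{-q}$, it avoids $\Delta_3$. In that case let $U$ be the component of the complement of $\mathcal C$ that contains $\Delta$. Its inner boundary is $\sigma$-correct in both samples, and the value of $U$ is determined by the spins off $U^\circ$. By the Markov property, $F$ has conditional mean $\mu_U^\sigma(F)$ in both samples. This proves (13).

Hence $\mu^\sigma_\Lambda$ converges to a Gibbs state $\mu_\sigma$, which is invariant under $\ell\mathbb Z^2$.

**Proof of (c).** Let $G$ depend on the particles outside $\Delta_{q+1}$. Make the same exploration with a single sample. Except with probability $C|\Delta_{q/2}|e^{-q/2}$, it yields a set $U\supset\Delta_{q/2}$. Given $U$ and the configuration outside it, (13) shows that the mean of $F$ is $\mu_\sigma(F)+O(|\Delta|e^{-q/2})$. The covariance of $F$ and $G$ is therefore at most $C|\Delta|e^{-q/3}$. Since $\ell\le Cz^{1/h}\log^2z$, this proves (c). The bound is uniform in $G$, so $\mu_\sigma$ has trivial tail and is extremal.

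**Proof of (b).** Let $\nu$ be a periodic Gibbs state, and let $\Lambda_N$ be a square of $N\times N$ blocks. Let $\mathcal C$ now be the component of $\Lambda_N^c\cup\{\text{incorrect blocks}\}$ that contains $\Lambda_N^c$.

Under $\mu_\sigma$, the set $\mathcal C\cap\Lambda_N$ is covered by the contours that meet $\partial\Lambda_N$. By (12),

$$\mu_\sigma\big(e^{|\mathcal C\cap\Lambda_N|}\big)\le e^{4N}.$$

In any Gibbs state, the probability of a given configuration $X'$ of roots in a square lies between $z^{|X'|}/\Xi_+$ and $z^{|X'|}/\Xi_-$. Here $\Xi_\pm$ are the partition functions of the square enlarged and shrunk by $h$. Thus $\nu\le e^{O(N)}\mu_\sigma$ on events that depend on a bounded neighborhood of $\Lambda_N$, at fixed $z$. Jensen's inequality gives $\nu(|\mathcal C\cap\Lambda_N|)=O(N)$.

Each component $U$ of the complement of $\mathcal C$ has a connected inner boundary, which is $\sigma$-correct for a single phase $\sigma$. Average a local observable $F$ over its translates in $\Lambda_N$ by the periods of $\nu$ that lie in $\ell\mathbb Z^2$. The expected fraction of translates within distance $q$ of $\mathcal C$ is $O_{F,q}(1/N)$. For the other translates, the Markov property and (13) apply. Therefore

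$$\nu(F)=\sum_\sigma a_\sigma^N\mu_\sigma(F)+O_F(e^{-q})+O_{F,q}(1/N).$$

Here $a^N_\sigma$ is the expected fraction of those periods that fall in components of phase $\sigma$, and it does not depend on $F$. Let $N\to\infty$ along a subsequence on which the $a^N_\sigma$ converge, and then let $q\to\infty$. This proves (b).

**Proof of (a).** As $z\to\infty$, we may take $\tau\to\infty$. So, by (12), a given block is $\sigma$-correct under $\mu_\sigma$ with probability tending to 1. Consequently, with probability tending to 1, any given square of side $3\ell$ is $\sigma$-aligned and contains a $\sigma$-good block. Such a square is aligned for no other phase. This distinguishes the states $\mu_\sigma$.

A translate of $\mu_\sigma$, or its reflection when $w=h$, is periodic and extremal. By (b) it is one of the $\mu_{\sigma'}$, and the alignment property just stated identifies which one. This gives all the symmetries in (a).

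Finally, since $p$ is differentiable, the mean density of roots in $\mu_\sigma$ is $zp'(z)$ [FV17, Ch. 6]. By (d) and the convexity of $p$ in $\log z$, this tends to $1/(wh)$. The density of misaligned particles tends to 0, and $\mu_{(V,a)}$ is invariant under $w\mathbb Z\times\mathbb Z$. The stated limits follow. ∎

## 3. Concluding remarks

**1.** Together with [HP22], the theorem determines the periodic Gibbs states at high fugacity for all parallel rectangles on $\mathbb Z^2$. When $w=1$, the system is a product of one-dimensional ones and has no transition. Our argument excludes the $2\times2$ square because it needs $\varepsilon^h\ell^2$ to be small: a block, which must be longer than the correlation length of a column, has to be free of defects most of the time.

**2.** The $3\times3$ square has the same exclusion rule as the lattice disk of diameter 3. It is one of the sliding disks left out of the analysis in [MSS19]. The theorem shows that it has six extremal periodic states.

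**3.** The convergent expansion (11) is a resummed one, in which each term contains infinitely many powers of $z^{-1/h}$. We have proved the formal series of [NKR15] only through order $z^{-(h-1)/h}$. We do not know whether the full power series in $z^{-1/h}$ converges.

**4.** The threshold $z_0$ produced by the proof is very large and grows with $w$ and $h$, so the result says nothing about the continuum. Boxes in three dimensions also remain open. There the cross-section of the columns can itself slide, and the first-order entropy used here does not select finitely many phases.
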